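\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\FZ}{\mathbb{Z}}
\newcommand{\FQ}{\mathbb{Q}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Integers represented by noncongruence subgroups]{The exceptional set in the local-global principle for noncongruence subgroups of $\SL_2(\FZ)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a subgroup $\Gamma$ of finite index in $\SL_2(\FZ)$ and primitive vectors $\mathbf u,\mathbf v$, we study the integers of the form $\mathbf u\gamma\mathbf v$ with $\gamma\in\Gamma$. We show that the number of integers up to $X$ which are not of this form, although no congruence excludes them, is
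$$O(\log\log\cdots\log X)$$
for any fixed number of logarithms. The earlier bounds in this problem save a power of $X$. It follows that the modular symbols with a single denominator $q$ take every value modulo $n$, for all $q$ outside a set which is equally sparse. For prime $q$ we also prove that a conjecture of Bettin et al.\ on generators of $\Gamma_1(L)$ holds in each finite quotient.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The subject of this paper is the set of integers which occur as a matrix entry in a subgroup of $\SL_2(\FZ)$.

Let $\Gamma$ be such a subgroup, $\mathbf u$ a primitive row vector and $\mathbf v$ a primitive column vector. Put
$$\cS=\{\mathbf u\gamma\mathbf v\mid\gamma\in\Gamma\}\subset\FZ.$$
For $\mathbf u=(0,1)$, for instance, $\cS$ consists of the denominators of the rational numbers in one cusp of $\Gamma$.

\begin{defn}
An integer is {\bf admissible} if it is congruent to an element of $\cS$ modulo every positive integer. It is {\bf exceptional} if it is admissible and does not belong to $\cS$.
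\end{defn}

The local-global problem asks how many exceptional integers there are. It is elementary for congruence subgroups. For other groups the basic result was obtained by the circle method in \cite{BK}.

\begin{thm}[Bourgain--Kontorovich]
Suppose that $\Gamma$ is free and finitely generated, has no parabolic elements, and has critical exponent greater than $0.99995$. Then there are $O(X^{1-\varepsilon})$ exceptional integers in $[-X,X]$, for some $\varepsilon>0$.
\end{thm}

Bourgain and Kontorovich remark that the exceptional set may even be finite. Zhang \cite{Zhang} obtained a power saving for thin groups with parabolic elements and large critical exponent. The problem is already open for noncongruence subgroups of finite index, and for these groups too we know of no published bound which saves more than a power of $X$.

The case of finite index contains a question on modular symbols. Mazur and Rubin conjectured that the symbols with a single large denominator $q$ are equidistributed modulo a prime. This was proved on average over $q$ by Lee and Sun \cite{LS} and by Constantinescu and Nordentoft \cite{CN}, and the latter paper also settles some Eisenstein cases. For an individual $q$ it is not known in general that every residue occurs. The recent preprint \cite{Cusp} proves that it does when $q$ is a large power of a fixed prime.

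\begin{defn}
A set of integers is {\bf very sparse} if for every $k$ it has $O_k(\log^{(k)}X)$ elements in $[-X,X]$ as $X\to\infty$, where $\log^{(k)}$ is the $k$-fold iterated logarithm.
\end{defn}

We prove the following.

\begin{thm}[Main theorem]\label{main}
Let $\Gamma$ be any subgroup of finite index in $\SL_2(\FZ)$, and let $\mathbf u,\mathbf v$ be primitive. Then the set of exceptional integers is very sparse.
\end{thm}

In particular, the modular symbols with denominator $q$ cover the homology of a modular curve modulo $n$ for all $q$ outside a very sparse set (Corollary \ref{symbols}).

We do not prove that the exceptional set is finite. For primes, however, the method gives a weaker conclusion with only finitely many exceptions (Theorem \ref{primes}). It shows that there are finitely many exceptional primes when $\Gamma$ has index two in its congruence closure. It also proves, for primes and in each finite quotient, Conjecture 3.1 of Bettin et al.\ \cite{B+}.

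The proof never treats one integer alone. We take several integers which are congruent modulo many small primes and incongruent modulo one larger prime, and show that they cannot all be exceptional. The use of divisors of $q-q'$ in prescribed residue classes, in order to compare matrices with entries $q$ and $q'$, appears in the proof of \cite[Theorem 3.2]{B+}. The other borrowed tools are credited where they are used.

Here is an outline. Section 2 shows that a finite quotient of $\SL_2(\FZ)$ is independent of its conjugates by suitable rational translations. The main theorem is proved in Section 3 and applied to modular symbols in Section 4. Section 5 contains the finiteness results for primes.

\section*{Notations and conventions}
The following notation is in force everywhere below.
\begin{enumerate}
\item $G=\SL_2(\FZ)$, and $\Gamma(n)$ is the principal congruence subgroup of level $n$.
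\item $T^x=\mat1x01$ and $W^x=\mat10x1$ for $x\in\FQ$. These are called elementary matrices.
\item $c(\gamma)$ is the lower left entry of $\gamma$. A pair $(a,c)$ on which a matrix acts from the left is a column vector.
\item $\rho:G\to Q$ is a homomorphism onto a finite group, and $N\geq2$ is an integer with $\rho(T^N)=1$. We put $R=\rho(\Gamma(N))$ and $r=|R|$. The group $R$ is normal in $Q$.
\item $p$ and $\ell$ are primes, and $\varphi$ is Euler's function.
\item For a finite set $\cP$ of primes, $\Pi(\cP)$ is their product. Divisors are positive.
\item $\log^*X$ is the least $k$ with $\log^{(k)}X\leq1$, and $\exp^{(k)}$ is the $k$-fold iterated exponential.
\item For a large real number $Z$ we put $Z'=\exp((\log Z)^3)$.
\end{enumerate}

\section{Finite quotients of the modular group}
We begin with a form of the theorem of Fricke and Wohlfahrt \cite{Wo}.

\begin{lem}\label{level}
\begin{enumerate}
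\item $\rho$ is trivial on the unipotent elements of $\Gamma(N)$.
\item $\rho(\Gamma(n))=R$ for every multiple $n$ of $N$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Such an element is conjugate in $G$ to a power of $T^N$.

(2) Let $\gamma=\mat abcd\in\Gamma(N)$. After multiplying on the left by a power of $T^N$, we may assume that $a$ has an inverse $\bar a$ modulo $n$. Then
\begin{equation}\label{diag}
W^{-c\bar a}\gamma T^{-b\bar a}\equiv\mat a00{\bar a}\pmod n.
\end{equation}
The same reduction applies to the unipotent element $\mat a{1-a}{a-1}{2-a}$ of $\Gamma(N)$, and gives the same diagonal matrix. Hence $\rho(\gamma)\in\rho(\Gamma(n))$.
\end{proof}

For subgroups $K,K'$ of $\SL_2(\FQ)$, write $K\sim K'$ if $K\cap\Gamma(n)=K'\cap\Gamma(n)$ for some $n$. A rational conjugate of $\Gamma(n)$ contains a principal congruence subgroup, so conjugation by $\SL_2(\FQ)$ preserves this equivalence relation.

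Let $\mathcal K$ be the finite set of groups $\Gamma(N)\cap\rho^{-1}(R_0)$, where $R_0$ is a proper normal subgroup of $R$. For $K\in\mathcal K$, the set
$$P_K=\{g\in\SL_2(\FQ)\mid g^{-1}Kg\sim K\}$$
is a group containing $\Gamma(N)$. Define
$$t_p=\mat{p^{-\varphi(N)}}00{p^{\varphi(N)}},\qquad\Sigma_K=\{p\nmid N\mid t_p\in P_K\}.$$
Let $\Sigma$ be the union of the sets $\Sigma_K$ and the set of prime divisors of $N$.

The last step in the next proof is the choice of an auxiliary prime which is used to show that Mennicke symbols over $\FZ$ are trivial (cf.\ \cite{BMS}).

\begin{lem}\label{density}
$\Sigma$ has density zero in the set of primes.
\end{lem}
\begin{proof}
Fix $K\in\mathcal K$, and let $\pi:\Gamma(N)\to F=\Gamma(N)/K$ be the quotient map. A primitive vector $(a,c)\equiv(1,0)\pmod N$ is the first column of some $\gamma\in\Gamma(N)$, which is unique up to a power of $T^N$ on the right. Put $[a,c]=\pi(\gamma)$. By Lemma \ref{level},
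\begin{equation}\label{moves}
[a+Nc,c]=[a,c]=[a,c+Na].
\end{equation}
Let $e=2\varphi(N)\,|\mathrm{Aut}\,F|\,|F|$. We claim that
\begin{equation}\label{scale}
[a,p^ec]=[a,c]\qquad\text{for }p\in\Sigma_K,\ p\nmid a.
\end{equation}

On a suitable $\Gamma(n)$ the maps $\pi$ and $h\mapsto\pi(t_pht_p^{-1})$ have the same kernel, and both are onto $F$ by Lemma \ref{level}. So they differ by an automorphism of $F$. Write $t=t_p^{|\mathrm{Aut}\,F|}=\mat{1/s}00s$. After replacing $n$ by a multiple, we have $Ns^2\mid n$ and $\pi(tht^{-1})=\pi(h)$ for $h\in\Gamma(n)$.

Let $H$ be the group of $\gamma=\mat abcd\in\Gamma(N)$ with $Ns^2\mid b$. For such $\gamma$,
$$t\gamma t^{-1}=\mat a{b/s^2}{s^2c}d\in\Gamma(N).$$
The homomorphisms $\pi(\gamma)$ and $\pi(t\gamma t^{-1})$ on $H$ coincide on the normal subgroup $\Gamma(n)$ and map it onto $F$. Therefore $\psi(\gamma)=\pi(\gamma)^{-1}\pi(t\gamma t^{-1})$ is central in $F$, and $\psi$ is a homomorphism. It is trivial on $\Gamma(n)$, $T^{Ns^2}$ and $W^N$. If $\gcd(a,n)=1$, then (\ref{diag}) shows that $\psi(\gamma)$ depends only on $a$, and we denote it by $\psi(a)$.

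When $\gcd(a,n)=1$, the matrix defining $[a,c]$ can be chosen in $H$. Thus $[a,s^2c]=[a,c]\psi(a)$, and repeating this $|F|$ times gives (\ref{scale}). If we know only that $p\nmid a$, we first add a multiple of $Np^ec$ to $a$ so as to make it prime to $n$. This changes neither side of (\ref{scale}), and the claim follows.

Now suppose that $\Sigma_K$ has upper density greater than $1/k$ for an integer $k$, and put $n_0=4N^2e\,k!$. Let $\gamma\in\Gamma(n_0)$ have first column $(a,c)$. We show that $\pi(\gamma)=1$. This is clear if $c=0$. Otherwise Dirichlet's theorem gives a prime $\ell\equiv-a\pmod{n_0c}$. Then $[a,c]=[-\ell,c]$, and $(\ell-1)/2$ is prime to $n_0$.

The subgroup of $(\FZ/\ell\FZ)^\times$ generated by $\Sigma_K\setminus\{\ell\}$ has index less than $k$, by the prime number theorem for progressions. This index divides $\gcd(\ell-1,n_0)=2$, so the subgroup contains the squares. The group of squares has order prime to $e$, and $-1$ is not a square. Hence there is a product $z$ of primes in $\Sigma_K\setminus\{\ell\}$ with $z^ec\equiv\pm N\pmod\ell$. Both sides are divisible by $N$, so the congruence holds modulo $N\ell$. Since $-\ell\equiv1\pmod{N^2}$, (\ref{moves}) and (\ref{scale}) give
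$$[-\ell,c]=[-\ell,z^ec]=[-\ell,\pm N]=[1,\pm N]=1.$$
So $\pi$ is trivial on $\Gamma(n_0)$. As $F\neq1$, this contradicts Lemma \ref{level}.
\end{proof}

\subsection{Independence of translates}
The next proposition is a relative of Ihara's lemma, which is used for noncongruence subgroups in \cite{CDT}. Since we may discard the primes of $\Sigma$, we do not need the congruence subgroup property of $\SL_2(\FZ[1/p])$.

\begin{prop}\label{indep}
Suppose that the denominator of $\theta\in\FQ$ is divisible by a prime $p\notin\Sigma$. Let $\Delta\subset\Gamma(N)$ be a congruence subgroup with $T^\theta\Delta T^{-\theta}\subset\Gamma(N)$. Then
$$\Delta\to R\times R,\qquad h\mapsto\big(\rho(h),\rho(T^\theta hT^{-\theta})\big)$$
is surjective.
\end{prop}
\begin{proof}
Each coordinate is surjective by Lemma \ref{level}. If the map is not, then Goursat's lemma gives $K,K'\in\mathcal K$ with $K\sim T^{-\theta}K'T^\theta$. Thus $P_K$ contains both $\Gamma(N)$ and $T^{-\theta}\Gamma(N)T^\theta$.

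Let $U$ and $U_N$ be the closures of $P_K$ and $\Gamma(N)$ in $\SL_2$ of the finite adeles. The group $U_N$ is the kernel of $\SL_2(\hat\FZ)\to\SL_2(\FZ/N\FZ)$, and $p\nmid N$. So $U$ contains the factor $\SL_2(\FZ_p)$ and its conjugate by $T^\theta$. The conjugate is not contained in $\SL_2(\FZ_p)$, because $\theta\notin\FZ_p$. As $\SL_2(\FZ_p)$ is a maximal subgroup of $\SL_2(\FQ_p)$, we obtain $\SL_2(\FQ_p)U_N\subset U$, and in particular $t_p\in U$.

The open set $t_pU_N$ therefore contains some $g\in P_K$. Then $t_p^{-1}g$ lies in $\SL_2(\FQ)\cap U_N=\Gamma(N)$. Hence $t_p\in P_K$, contrary to $p\notin\Sigma$.
\end{proof}

\section{Proof of the main theorem}
For $\gamma_0\in G$, let $E(\gamma_0)$ be the set of integers $q\equiv c(\gamma_0)\pmod N$ for which no $\gamma\in G$ satisfies
$$c(\gamma)=q,\qquad\rho(\gamma)=\rho(\gamma_0).$$
This set depends only on $\rho(\gamma_0)$ and on $\gamma_0$ modulo $N$, so there are finitely many such sets.

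\begin{thm}\label{fibre}
$E(\gamma_0)$ is very sparse.
\end{thm}

Theorem \ref{main} is a consequence. Choose $g_1\in G$ with bottom row $\mathbf u$ and $g_2\in G$ with first column $\mathbf v$, so that $\cS=c(g_1\Gamma g_2)$. Let $\rho$ be the quotient by the normal core of $\Gamma$. Then $g_1\Gamma g_2$ is a union of fibres of $\rho$, and every exceptional integer lies in $E(\gamma_0)$ for some $\gamma_0\in g_1\Gamma g_2$.

Let $(c_0,d_0)$ be the bottom row of $\gamma_0$. Since $E(\gamma_0T)=E(\gamma_0)$, we assume in this section that $\gcd(d_0,N)=1$.

\subsection{Plan of the proof}
The {\it type} of an integer $q$ at $p$ is $\min(\mathrm{ord}_p\,q,2)$. We say that two integers {\it agree} at $p$ in each of the following cases:
\begin{itemize}
\item both have type $0$, and they are congruent modulo $p$;
\item both have type $1$, and they are congruent modulo $p^3$;
\item both have type $2$.
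\end{itemize}
This is an equivalence relation, and it implies congruence modulo $p$. Integers $q_1,\dots,q_m$ with $m\geq2$ are {\it split} at $p$ if they have the same type and no two of them agree. That type is then $0$ or $1$.

Suppose that $q_1,\dots,q_m$ agree at many primes near $Z$ and near $Z'$, and are split at a larger prime $\ell$. We shall find matrices $\gamma_i=AB_i$ with $c(\gamma_i)=q_i$ and the following properties.\\

\noindent\fbox{\begin{minipage}{0.96\textwidth}
1. The factor $A$, over which we have no control, is the same for all $i$.\\
2. The values $\rho(B_i)$ depend on a parameter $h$, and they are pairwise independent as $h$ varies.\\
3. The construction works for $\ell$ as large as $\exp(Z^{1/20})$.
\end{minipage}}\\

By 1 and 2, for large $m$ the values $\rho(\gamma_i)$ fill a coset of $R$ for some $h$. So some $q_i$ lies outside $E(\gamma_0)$. By 3, only about $\log^*X$ scales $Z$ are needed to tell apart the integers up to $X$. Ramsey's theorem then bounds the size of $E(\gamma_0)$.

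\subsection{Products of small primes}
A {\it $(Z,\delta)$-set} is a set of at least $\delta Z/\log Z$ primes in $(Z/2,Z]$ which are congruent to one another modulo $N$. For a Dirichlet character $\chi$ and a set $\cP$ of primes not dividing its modulus, put
$$D_\cP(\chi)=\sum_{p\in\cP}|1-\chi(p)|^2=2|\cP|-2\,\mathrm{Re}\sum_{p\in\cP}\chi(p).$$

\begin{lem}\label{cover}
Let $N\mid w$, and let $\cP$ be a set of $P\geq N$ primes which do not divide $w$ and are congruent modulo $N$. There is a unit $\xi$ modulo $w$, with $\xi\equiv1\pmod N$, which has the following property.

Let $n$ be a multiple of $w$ prime to $\Pi(\cP)$. Suppose that $D_\cP(\chi)\geq8(\log n+N)$ for every $\chi$ modulo $n$ which is not induced from a character modulo $w$. Then every unit $b$ modulo $n$ with $b\equiv\xi\pmod w$ is congruent to a divisor of $\Pi(\cP)$.
\end{lem}
\begin{proof}
At least $2^{P-N}$ subsets of $\cP$ have cardinality divisible by $\varphi(N)$, and their products are $1$ modulo $N$. So some class $\xi$ modulo $w$ with $\xi\equiv1\pmod N$ contains at least $2^{P-N}/\varphi(w)$ divisors of $\Pi(\cP)$.

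The number of divisors congruent to $b$ modulo $n$ is
$$\frac1{\varphi(n)}\sum_{\chi\bmod n}\bar\chi(b)\prod_{p\in\cP}(1+\chi(p)).$$
The induced characters contribute at least $2^{P-N}$ to the sum. Since $|1+z|^2=4-|1-z|^2$ for $|z|=1$, each other term has absolute value at most $2^P\exp(-D_\cP(\chi)/8)\leq2^Pe^{-N}/n$. Hence the sum is positive.
\end{proof}

Call $\chi$ {\it biased} on $\cP$ if $\mathrm{Re}\sum_{p\in\cP}\chi(p)\geq|\cP|/4$. We count the biased characters as in Linnik's treatment of the least nonresidue.

\begin{lem}\label{sieve}
Let $\cP$ be a set of $P\geq1$ primes not exceeding $Z$, and let $k$ be a positive integer. At most $2(16kZ/P)^k$ primitive characters of conductor at most $Z^{k/2}$ are biased on $\cP$.
\end{lem}
\begin{proof}
The large sieve inequality \cite[Theorem 7.13]{IK} gives
$$\sum_\chi\Big|\sum_{n\leq X}a_n\chi(n)\Big|^2\leq(Y^2+X)\sum_{n\leq X}|a_n|^2,$$
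where $\chi$ runs over the primitive characters of conductor at most $Y$. Apply it to $(\sum_{p\in\cP}\chi(p))^k$ with $X=Y^2=Z^k$. Here $\sum|a_n|^2\leq k!\,P^k$, and each biased character contributes at least $(P/4)^{2k}$ to the left side.
\end{proof}

We also use Linnik's theorem in the following form \cite[Chapter 18]{IK}. There is an absolute constant $L_0$ such that, for $n\geq2$ and $X\geq n^{L_0}$, each reduced class modulo $n$ contains $\gg X/(n^2\log X)$ primes up to $X$.

\begin{prop}\label{smooth}
Fix $\delta,C>0$, and let $Z$ be large in terms of $N,\delta,C$. Suppose that $N\mid w$ and $w\leq\exp(Z^{1/10})$. Let $\cP$ be a $(Z,\delta)$-set of primes not dividing $w$.
\begin{enumerate}
\item There is a unit $\xi$ modulo $w$, with $\xi\equiv1\pmod N$, which has the following property. If $(v,z)$ is primitive, $\gcd(v,w)=1$, $z\equiv\xi\pmod w$ and $|z|\leq w^C$, then there are a prime $a>Z$ and a divisor $x_1$ of $\Pi(\cP)$ with
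$$a\equiv v\pmod{wz},\qquad x_1\equiv z\pmod{wa}.$$
\item Let $\cP'$ be a $(Z',\delta)$-set of primes not dividing $w$. There are a $(Z,\delta/2)$-set $\cP_1\subset\cP$ and a unit $\eta$ modulo $w$, with $\eta\equiv1\pmod N$, such that every unit modulo $w\Pi(\cP_1)$ which is $\eta$ modulo $w$ is congruent to a divisor of $\Pi(\cP')$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Take $\xi$ from Lemma \ref{cover}. Put $k=\lceil Z^{1/5}\rceil$ and $Y=Z^{k/2}$. By Lemma \ref{sieve}, the number of primitive characters of conductor at most $Y$ which are biased on $\cP$ is at most
$$2(16k\delta^{-1}\log Z)^k\leq Y^{1/2}.$$
Their conductors have $O(Y^{1/2}\log Y)$ prime factors in all. On the other hand $w|z|=Y^{o(1)}$, so Linnik's theorem gives $Y^{1-o(1)}$ primes $a\equiv v\pmod{wz}$ with $Z<a\leq Y/w$. Choose one which divides none of those conductors.

A character $\chi$ modulo $wa$ which is not induced from modulus $w$ has conductor divisible by $a$, so it is not biased. Thus $D_\cP(\chi)\geq|\cP|\geq8(\log Y+N)$. Since $z$ is a unit modulo $wa$, Lemma \ref{cover} gives $x_1$.

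(2) Put $n=w\Pi(\cP)$ and $P'=|\cP'|$. We have $n\leq e^{2Z}$. Call a character $\chi$ modulo $n$ {\it small} if $D_{\cP'}(\chi)<P'/Z^2$. Choose successively, for as long as possible, a small character $\chi_j$ and a prime $p_j\in\cP$ such that the conductor of $\chi_j$ is divisible by $p_j$ and prime to $p_1\cdots p_{j-1}$. This stops after $J\leq Z$ steps.

The $2^J$ products of subsets of $\{\chi_1,\dots,\chi_J\}$ are distinct. Indeed, if $j$ is the first index at which two subsets differ, then $p_j$ divides the conductor of the quotient of their products. The function $D_{\cP'}^{1/2}$ is subadditive on products, so each product has $D_{\cP'}\leq P'$ and is biased on $\cP'$. Lemma \ref{sieve} for $\cP'$, with $k=\lceil4Z/\log Z'\rceil$, gives
$$2^J\leq2(16k\delta^{-1}\log Z')^k.$$
Hence $J\ll k\log Z\ll Z/(\log Z)^2$, and $\cP_1=\cP\setminus\{p_1,\dots,p_J\}$ is a $(Z,\delta/2)$-set.

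Because the process has stopped, a character modulo $w\Pi(\cP_1)$ which is not induced from modulus $w$ satisfies $D_{\cP'}(\chi)\geq P'/Z^2\geq8(2Z+N)$. Now apply Lemma \ref{cover} to $\cP'$.
\end{proof}

We need one bound on the size of matrices.

\begin{lem}\label{short}
Let $w\geq2$, and let $f$ be a homomorphism on $\Gamma(w)$ whose image has at most $s$ elements. Then every value of $f$ is taken at a matrix whose absolute row sums are at most $w^{9s}$.
\end{lem}
\begin{proof}
Each element of $\SL_2(\FZ/w\FZ)$ has the form $W^iT^jW^kT^l$ with exponents in $[0,w)$. To see this, use $W^{-i}$ to make the lower left entry a unit. By Schreier's lemma, $\Gamma(w)$ is therefore generated by products of nine elementary matrices with absolute row sums at most $w$. Each value of $f$ is taken at a product of at most $s$ of these generators.
\end{proof}

\subsection{Simultaneous representations}
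We now establish the properties 1, 2 and 3.

\begin{prop}\label{simul}
Fix $m\geq2$ and $\delta>0$, and let $Z$ be large in terms of $\rho,N,m,\delta$. Suppose that $q_1,\dots,q_m\equiv c_0\pmod N$ agree with one another at all primes of a $(Z,\delta)$-set $\cP$ and of a $(Z',\delta)$-set $\cP'$. Suppose also that they are split at a prime $\ell\notin\Sigma$ with
$$\ell d_0\equiv-1\pmod N,\qquad Z'<\ell\leq\exp(Z^{1/20}).$$
Then there are a multiple $w$ of $N$, homomorphisms $\rho_i:\Gamma(w)\to R$, and elements $b_i\in Q$ lying in one coset of $R$, with the following properties.
\begin{enumerate}
\item For $i\neq j$, the map $(\rho_i,\rho_j)$ is onto $R\times R$.
\item For each $h\in\Gamma(w)$ there are $\sigma\in Q$ and $\gamma_1,\dots,\gamma_m\in G$ with
$$c(\gamma_i)=q_i,\qquad\gamma_i\equiv\gamma_0\pmod N,\qquad\rho(\gamma_i)=\sigma\rho_i(h)b_i.$$
\end{enumerate}
\end{prop}
\begin{proof}
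Put $(\lambda,\mu)=(\ell,1)$ if the type at $\ell$ is $0$, and $(\lambda,\mu)=(\ell^2,\ell)$ if it is $1$. In both cases the integers $q_i/\mu$ are distinct units modulo $\lambda$. Let $w=N\lambda$. Then $w\leq\exp(Z^{1/10})$, and no prime of $\cP\cup\cP'$ divides $w$.

\medskip
{\it Step 1: the auxiliary primes.} After dividing $\delta$ by $3$, we may assume that the type of $q_1$ is constant on $\cP$ and constant on $\cP'$. We use Proposition \ref{smooth} with $C=9r^m+2$, and distinguish three cases.
\begin{itemize}
\item[(a)] The type is $0$ on both sets. Take $\cP_1$ and $\eta$ from part (2), and then take $\xi$ from part (1) applied to $\cP_1$.
\item[(b)] The type is $1$ on one of the sets, which we call $\cP_1$. Take $\xi$ from part (1) applied to $\cP_1$, and put $\eta=\xi^2$.
\item[(c)] Otherwise the type is $2$ on one of the sets, which we call $\cP_1$. Take $\xi$ in the same way, and put $\eta=\xi$.
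\end{itemize}
If $\cP_1=\cP'$, part (1) is applied with $Z'$ in place of $Z$. We represent $\xi$ by an integer in $[1,w]$.

\medskip
{\it Step 2: the homomorphisms.} Choose integers $e_i$, and an integer $v_0\in[1,w^2]$, with
\begin{equation}\label{data}
\xi\eta e_i\equiv\frac{q_i-q_1}\mu\ (\mathrm{mod}\ w),\quad
\eta v_0\equiv\frac{q_1}\mu+\ell\ (\mathrm{mod}\ \lambda),\quad
v_0\equiv1\ (\mathrm{mod}\ N\xi).
\end{equation}
The $e_i$ are divisible by $N$ and distinct modulo $\lambda$, and $v_0$ is prime to $w\xi$. Put
$$\alpha_i=\mat1{e_i}0\lambda,\qquad\rho_i(h)=\rho(\alpha_ih\alpha_i^{-1}).$$
We have $\alpha_i\Gamma(w)\alpha_i^{-1}\subset\Gamma(N)$, so $\rho_i$ maps $\Gamma(w)$ to $R$. It is trivial on unipotent elements by Lemma \ref{level}. Since $\alpha_i=T^{(e_i-e_j)/\lambda}\alpha_j$, Proposition \ref{indep} with $\Delta=\alpha_j\Gamma(w)\alpha_j^{-1}$ proves (1).

The vector $\alpha_i(v_0,\xi)=(v_0+e_i\xi,\lambda\xi)$ is primitive, because $\eta(v_0+e_i\xi)\equiv q_i/\mu\pmod\ell$. It is congruent to $(1,\lambda)$ modulo $N$. Choose $B_i^0\in G$ with this first column and with lower right entry divisible by $N$. The $B_i^0$ are then congruent modulo $N$. So the elements $b_i=\rho(B_i^0)$ lie in one coset of $R$.

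\medskip
{\it Step 3: a good representative of $h$.} Let $h\in\Gamma(w)$. Only the values $\rho_i(h)$ matter. By Lemma \ref{short} we may assume that $(v,z)=h(v_0,\xi)$ satisfies $|z|\leq w^C$. This vector is primitive and congruent to $(v_0,\xi)$ modulo $w$. Take $a$ and $x_1\mid\Pi(\cP_1)$ from Proposition \ref{smooth}(1). We pass from $(v,z)$ to $(a,x_1)$ by a power of $T^w$ followed by a power of $W^w$, and every $\rho_i$ is trivial on these matrices. So we may assume that
$$h(v_0,\xi)=(a,x_1).$$

In case (a), Proposition \ref{smooth}(2) gives $y_1\mid\Pi(\cP')$ with $y_1\equiv\eta\pmod w$ and $ay_1\equiv q_1\pmod{x_1}$. In case (b) put $y_1=x_1^2$, and in case (c) put $y_1=x_1$. By these choices and the definition of agreement, we have in all cases
\begin{equation}\label{xy}
(a,x_1,y_1)\equiv(v_0,\xi,\eta)\pmod w,\qquad x_1y_1\mid q_i-q_1.
\end{equation}

\medskip
{\it Step 4: the common factor.} Put
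$$x=\lambda x_1,\qquad y=\mu y_1,\qquad u=\frac{q_1-ay}x.$$
We check that $u$ is an integer prime to $y$.

By (\ref{data}) and (\ref{xy}), $q_1/\mu-ay_1\equiv-\ell\pmod\lambda$. If the type at $\ell$ is $0$, then $u$ is integral at $\ell$ and $\ell\nmid y$. If it is $1$, then $\ell^2$ divides $q_1-ay$ exactly, so $u$ is a unit at $\ell$.

In case (a) we have $x_1\mid q_1-ay_1$ if $\mu=1$. If $\mu=\ell$, we make the choice in Step 3 with $a\mu y_1\equiv q_1\pmod{x_1}$ instead, which Proposition \ref{smooth}(2) equally allows. Thus $x_1\mid q_1-ay$. Moreover $ux\equiv q_1$ is a unit modulo $y_1$.

In cases (b) and (c), $x_1$ and $y_1$ have the same prime factors. At each of them, one of $q_1$ and $ay$ has order $1$ and the other has order at least $2$. So $u$ is a unit there.

Hence there is $A\in G$ with bottom row $(y,u)$.

\medskip
{\it Step 5: the matrices.} The numbers $f_i=(q_i-q_1)/(x_1y)$ are integers, and $f_i\equiv e_i\pmod w$ by (\ref{data}) and (\ref{xy}). Put
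$$B_i=T^{(f_i-e_i)/\lambda}\,(\alpha_ih\alpha_i^{-1})\,B_i^0,\qquad\gamma_i=AB_i.$$
The exponent of $T$ is a multiple of $N$. So $B_i\equiv B_i^0\pmod N$ and $\rho(\gamma_i)=\rho(A)\rho_i(h)b_i$. The first column of $B_i$ is
$$T^{(f_i-e_i)/\lambda}\alpha_i(a,x_1)=(a+f_ix_1,\,x).$$
Therefore
$$c(\gamma_i)=y(a+f_ix_1)+ux=ay+(q_i-q_1)+(q_1-ay)=q_i.$$

The $\gamma_i$ are congruent modulo $N$. Let $(q_1,d)$ be the bottom row of $\gamma_1$. The lower right entry of $B_1$ is divisible by $N$, so $A=\gamma_1B_1^{-1}$ gives $y\equiv-dx\pmod N$. As $x_1\equiv y_1\equiv1\pmod N$, we get $d\equiv-\ell^{-1}\equiv d_0\pmod N$. Thus $\gamma_1$ and $\gamma_0$ have the same bottom row modulo $N$. After multiplying $A$ on the left by a power of $T$, we have $\gamma_i\equiv\gamma_0\pmod N$ for all $i$. This proves (2) with $\sigma=\rho(A)$.
\end{proof}

\begin{cor}\label{notall}
In the situation of Proposition \ref{simul}, if $m\geq r^2$, then some $q_i$ is not in $E(\gamma_0)$.
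\end{cor}
\begin{proof}
Choose $h$ uniformly in the finite group $\Gamma(w)/\bigcap_i\ker\rho_i$. The elements $\rho_i(h)b_i$ are uniformly distributed on one coset of $R$ and are pairwise independent. The number of $i$ for which $\rho_i(h)b_i$ is a given element of the coset has mean $m/r$ and variance $m(r-1)/r^2$. By Chebyshev's inequality it vanishes with probability at most $(r-1)/m$.

Since $r(r-1)<m$, there is an $h$ for which every element of the coset occurs. The values $\rho(\gamma_i)$ then fill a coset of $R$. This coset contains $\rho(\gamma_0)$, because $\gamma_i\equiv\gamma_0\pmod N$.
\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Theorem \ref{fibre}]
Put
$$m=\max(r^2,2),\qquad M=3m^2,\qquad\delta_0=\frac1{4\varphi(N)},\qquad\delta=\delta_0\Big/\binom Mm.$$
Let $Z_0$ be large and $Z_{j+1}=\exp(Z_j^{1/60})$. Then
\begin{equation}\label{scales}
Z_j'<Z_{j+1}/2,\qquad Z_{j+1}<Z_{j+1}'=\exp(Z_j^{1/20}).
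\end{equation}
The numbers $s_j=Z_j^{1/120}$ satisfy $s_{j+1}\geq\exp s_j$. Hence $Z_J\geq X$ for $J=\log^*X$.

Let $\cQ_{2j}$ be the set of primes $p\notin\Sigma$ in $(Z_j/2,Z_j]$ with $pd_0\equiv-1\pmod N$. Define $\cQ_{2j+1}$ in the same way with $Z_j'$. By Lemma \ref{density} and the prime number theorem for progressions, these are a $(Z_j,\delta_0)$-set and a $(Z_j',\delta_0)$-set.

Let $X$ be large, and let $E$ be the part of $E(\gamma_0)\cap[-X,X]$ in one residue class modulo the fixed number $\Pi(\cQ_0\cup\cQ_1)^3$. It suffices to bound $|E|$. Call an $m$-element subset of $E$ {\it coherent at $i$} if its members all agree at no fewer than $|\cQ_i|/\binom Mm$ primes of $\cQ_i$. Every such subset is coherent at $0$ and at $1$. None is coherent at $2J$, because the difference of two members has $O(\log X)$ prime factors. Colour each $m$-element subset by the least $i$ at which it is not coherent, so that $2\leq i\leq2J$.

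Suppose that there are $M$ elements of $E$ all of whose $m$-element subsets have the same colour $i$. For each $p\in\cQ_i$, at least $m^2$ of these elements have the same type at $p$. Among them there are either $m$ which agree at $p$ or $m$ which are split at $p$. If the first alternative held for every $p\in\cQ_i$, then one of the $\binom Mm$ subsets would be coherent at $i$, which is false. So some subset $\{q_1,\dots,q_m\}$ is split at a prime $\ell\in\cQ_i$.

Put $j=\lfloor i/2\rfloor-1$. This subset is coherent at $2j$ and at $2j+1$, and $Z_j'<\ell\leq\exp(Z_j^{1/20})$ by (\ref{scales}). This contradicts Corollary \ref{notall} with $Z=Z_j$.

Thus $E$ has no monochromatic subset of size $M$. The bound of Erd\H os and Rado \cite{ER} in Ramsey's theorem gives a constant $C_1=C_1(m,M)$ with the following property: if the $m$-element subsets of a set of size at least $\exp^{(m)}(C_1t)$ are coloured with $t$ colours, then there is a monochromatic subset of size $M$. We conclude that
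$$|E|\leq\exp^{(m)}(2C_1\log^*X).$$
For each $k$ and all large $X$ we have $2C_1\log^*X\leq\log^{(k+m)}X$, and so $|E|\leq\log^{(k)}X$.
\end{proof}

\section{Modular symbols}
Let $L\geq3$, and let $X(L)$ be the compact modular curve of $\Gamma(L)$. If $a_0/q$ and $a/q$ are reduced fractions with $a\equiv a_0\pmod L$, then they define the same cusp of $X(L)$. The modular symbol $\{a_0/q,a/q\}$ is then a class in $H_1(X(L),\FZ)$.

\begin{cor}\label{symbols}
Fix $L\geq3$ and $n\geq1$. For all positive integers $q$ outside a very sparse set, and for every $a_0$ prime to $q$, each element of $H_1(X(L),\FZ/n\FZ)$ is of the form
$$\{a_0/q,a/q\},\qquad\gcd(a,q)=1,\quad a\equiv a_0\pmod L.$$
\end{cor}
\begin{proof}
The map $h\mapsto\{z,hz\}$ does not depend on the cusp $z$. It is a homomorphism of $\Gamma(L)$ onto $H_1(X(L),\FZ/n\FZ)$, and its kernel is normal in $G$ and contains $T^L$. Let $\rho$ be the quotient of $G$ by this kernel, and take $N=L$. Then $R=H_1(X(L),\FZ/n\FZ)$.

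Suppose that $q$ lies in none of the finitely many sets $E(\gamma_0)$. Let $g\in G$ have first column $(a_0,q)$, and let $h\in\Gamma(L)$. Since $q\notin E(hg)$, there is $\gamma$ with $c(\gamma)=q$ and $\rho(\gamma)=\rho(hg)$. Then $\gamma g^{-1}\in\Gamma(L)$, and $\{g\infty,\gamma\infty\}$ is the class of $h$.
\end{proof}

Now let $\mathcal E$ be an elliptic curve over $\FQ$ of conductor $L$. Suppose that $n$ is prime to the index of the image of $H_1(X(L),\FZ)$ in $H_1(\mathcal E,\FZ)$ under the modular parametrization. Outside a very sparse set of $q$, the symbols above then take every value in $H_1(\mathcal E,\FZ/n\FZ)$. Thus the residues predicted by Mazur and Rubin all occur. Our argument gives no information on their frequencies.

\section{Finiteness for primes}
With $m=2$, Proposition \ref{simul} controls the quotient of two values of $\rho$. For primes this is enough to give finiteness.

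\begin{thm}\label{primes}
Let $\gamma_0\in G$, and put
$$S(q)=\{\rho(\gamma)\mid c(\gamma)=q,\ \gamma\equiv\gamma_0\ (\mathrm{mod}\ N)\}.$$
Then $S(q)^{-1}S(q)=R$ for all but finitely many primes $q\equiv c(\gamma_0)\pmod N$.
\end{thm}
\begin{proof}
The inclusion $S(q)^{-1}S(q)\subset R$ is clear. As $R$ is normal, we may again assume that $\gcd(d_0,N)=1$. Define the sets $\cQ_i$ as in Section 3.4, with $Z_0$ large enough for Proposition \ref{simul} with $m=2$ and $\delta=\delta_0/2$.

Suppose that equality fails for infinitely many primes. Then two of them, say $q_1\neq q_2$, are congruent modulo $\Pi(\cQ_0\cup\cQ_1)$ and satisfy $S(q_1)=S(q_2)$. Remove $q_1$ and $q_2$ from the sets $\cQ_i$. Let $i$ be least such that some $\ell\in\cQ_i$ does not divide $q_1-q_2$. Then $i\geq2$. The two primes are split at $\ell$, and they agree at all primes of the earlier sets.

Proposition \ref{simul} therefore applies with $Z=Z_{\lfloor i/2\rfloor-1}$. It shows that $S(q_1)^{-1}S(q_2)$ contains $b_1^{-1}\rho_1(h)^{-1}\rho_2(h)b_2$ for every $h$. These elements exhaust $R$, which is a contradiction.
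\end{proof}

\begin{cor}
If $\Gamma$ has index two in a congruence subgroup, then only finitely many primes are exceptional.
\end{cor}
\begin{proof}
After conjugating $\Gamma$, we may write $\cS=c(g\Gamma)$ for some $g\in G$. Let $\rho$ be the quotient by the normal core of $\Gamma$. Choose $N$ so that the congruence subgroup contains $\Gamma(N)$. Then $[\Gamma\Gamma(N):\Gamma]\leq2$.

An admissible prime $q$ is congruent modulo $N$ to $c(\gamma_0)$ for one of finitely many $\gamma_0\in g\Gamma$. Let $q$ be large. If $\Gamma(N)\subset\Gamma$, it suffices that $S(q)$ is not empty. Otherwise Theorem \ref{primes} gives $\gamma,\gamma'\in\gamma_0\Gamma(N)$ with lower left entry $q$ and $\gamma^{-1}\gamma'\notin\Gamma$. One of them lies in $\gamma_0\Gamma=g\Gamma$.
\end{proof}

For $q$ prime to $L$, let $H_q$ be the group generated by the matrices in $\Gamma_0(L)$ with upper left entry $q$. Bettin et al.\ conjecture that $H_q\supset\Gamma_1(L)$ for all large $q$, and they prove this for almost all integers and for almost all primes \cite[Conjecture 3.1 and Theorem 3.2]{B+}.

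\begin{cor}
Let $\Gamma$ be a subgroup of finite index in $\Gamma_0(L)$ which does not contain $\Gamma_1(L)$. Then $H_q\subset\Gamma$ for only finitely many primes $q$.
\end{cor}
\begin{proof}
Let $\rho$ be the quotient of $G$ by the normal core of $\Gamma$, and take $N$ divisible by $L$. Left multiplication by $\omega=\mat0{-1}10$ moves the upper left entry to the lower left. Apply Theorem \ref{primes} to $\gamma_0=\omega g_0$, where $g_0$ runs over $\Gamma_0(L)$ modulo $\Gamma(N)$. We find that $R\subset\rho(H_q)$ for all large primes $q$.

If also $H_q\subset\Gamma$, then $\Gamma(N)\subset\Gamma$. But $H_q$ contains $T$ and $W^L$, and these generate $\Gamma_1(L)$ together with $\Gamma(N)$. This is a contradiction.
\end{proof}

\begin{rem}
Corollary \ref{notall} needs many integers which separate at one scale, whereas Theorem \ref{primes} needs only two. We cannot exclude an infinite sequence of exceptional integers which converges in $\hat\FZ$ so quickly that only one term separates from the later ones at each scale. For this reason the finiteness of the exceptional set in Theorem \ref{main} remains open.
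\end{rem}

\end{document}
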